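\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\N}{{\bf N}}
\newcommand{\U}{{\cal U}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cL}{{\cal L}}
\newcommand{\Iso}{\mathop{\rm Iso}}

\begin{document}

\begin{titlepage}
\begin{center}
{\LARGE\bf Universal contractions, zero-dimensional spaces and the isometry problem}

\bigskip\bigskip
Claude. Autonomous unpublished manuscript

\bigskip\bigskip
ABSTRACT
\end{center}

We prove that the classification of zero-dimensional Polish metric spaces up to
isometry is as complicated as the classification of all Polish metric spaces:
it is a complete orbit equivalence relation. This answers a question of Gao and
Kechris. The result remains true for spaces with rational distances, and also
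for homogeneous zero-dimensional spaces. A prescribed set of distances gives a
complete problem if and only if it is dense in some interval $(0,c)$. The proof
rests on a generic map from one explicit space with rational distances onto the
Urysohn space, through which every isometry of the Urysohn space lifts. It also
shows that every Polish group is a quotient of a zero-dimensional Polish group.

\begin{center} CONTENTS \end{center}

1. The cone of distance matrices and the isometry problem.

2. Geometry of the group $B$ and of its contractions.

3. Universal contractions and the Urysohn space.

4. Spaces with rational distances as complete invariants.

5. Distance sets, homogeneous spaces and Polish groups.

Bibliography.
\end{titlepage}

\section{The cone of distance matrices and the isometry problem}

Let $\N=\{1,2,\dots\}$ and let
$$
\cR=\{(r_{ij})_{i,j\in\N}:\ r_{ii}=0,\ r_{ij}=r_{ji}\ge0,\ r_{ij}\le r_{ik}+r_{kj}\}
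$$
be the cone of {\it distance matrices}, with the product topology. A matrix
$r\in\cR$ is a semi-metric on $\N$. Identifying points at distance zero and
completing, we get a complete separable ({\it Polish}) metric space $X_r$, and
every nonempty Polish metric space arises in this way. Vershik \cite{V} studied
$\cR$ as a parameter space for all such spaces, and proved that for generic $r$
the space $X_r$ is the Urysohn space. We denote that space by $\U$ and its
metric by $\delta$.

Write $r\cong r'$ if $X_r$ and $X_{r'}$ are isometric. An equivalence relation
$E$ is {\it Borel reducible} to $E'$ if there is a Borel map $\Phi$ such that
$xEy$ holds exactly when $\Phi(x)E'\Phi(y)$. The position of $\cong$ in this
ordering is known.

\begin{theorem}[Clemens \cite{C}, Gao and Kechris \cite{GK}; see also \cite{CGK}]
\label{known}
\leavevmode

1) The orbit equivalence relation of any Borel action of a Polish group on a
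standard Borel space is Borel reducible to $\cong$.

2) One can assign to each $r\in\cR$ a nonempty closed set $F_r\subset\U$ so
that $r\mapsto\delta(u,F_r)$ is Borel for every $u\in\U$, and $r\cong r'$ if
and only if $gF_r=F_{r'}$ for some $g\in\Iso(\U)$.
\end{theorem}

We say that isometry is {\it complete on a class} $\cal C$ of Polish metric
spaces if there is a Borel map $\Phi:\cR\to\cR$ such that all the spaces
$X_{\Phi(r)}$ belong to $\cal C$ and
$$
r\cong r'\iff\Phi(r)\cong\Phi(r').
$$
By Theorem \ref{known}, the isometry relation on such a class is Borel
bireducible with the most complicated orbit equivalence relation.

For several classes the complexity has been determined. Compact spaces admit
real numbers as complete invariants (Gromov \cite{G}). For ultrametric spaces
(Gao and Kechris \cite{GK}) and for locally compact spaces (Malicki \cite{Ma})
the problem is equivalent to isomorphism of countable structures, which by
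Hjorth's theory of turbulence \cite{H} is strictly simpler than $\cong$. On
Banach spaces isometry is complete (Melleray \cite{Me}).

Gao and Kechris \cite{GK} asked for the exact complexity of isometry of
{\it zero-dimensional} Polish metric spaces, that is, those with a base of
clopen sets. Clemens \cite{C} proved that these spaces cannot be classified by
countable structures. Camerlo, Marcone and Motto Ros \cite{CMM} considered
spaces whose nonzero distances lie in a given set $A$. Isometry is complete if
$A$ contains an interval $(0,c)$, and is classifiable by countable structures
if $A$ is not dense in any such interval. In the remaining case, which includes
$A={\bf Q}_{>0}$, the spaces are zero-dimensional and the exact complexity was
left open. As far as we know, it was not known in either problem whether
isometry is complete.

In this paper we solve both problems. {\it Isometry is complete on the class of
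spaces with rational distances, and hence on the class of zero-dimensional
spaces} (Theorem \ref{main}). It is complete for every $A$ which is dense near
zero (Theorem \ref{sets}), and on the class of homogeneous zero-dimensional
spaces (Theorem \ref{homog}).

Every Polish space is a continuous image of a zero-dimensional one. The
difficulty is that the usual covers depend on a choice of nets, so that
isometries do not lift to them. We obtain a suitable cover by the method of
\cite{V}. There a matrix is called universal if its columns approximate every
admissible one-point extension; universal matrices form a dense $G_\delta$ set,
and all of them define the same space. We follow this scheme for contractions
from a fixed zero-dimensional group $B$ into $\U$. Universal contractions are
generic, and any two of them differ by an isometry of $B$. Since universality is
preserved by the isometries of $\U$, all these isometries lift to $B$. The new
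point is the use of two norms on $B$. One takes only rational values and makes
$B$ zero-dimensional. The other is additive on disjoint sets and allows finite
pieces of contractions to be amalgamated.

\section{Geometry of the group $B$ and of its contractions}

\subsection{Two norms}

Let $I=\N\times\N$, and call $I_n=\{n\}\times\N$ the $n$-th {\it row} of $I$.
For $x\subset I$ put $x_n=x\cap I_n$. We write $x+y$ for the symmetric
difference. Consider the group
$$
B=\{x\subset I:\ \mbox{all $x_n$ are finite and }2^{-n}|x_n|\to0\}
$$
and its countable subgroup $B_0$ of finite sets. Groups of this kind are
familiar from the theory of density ideals. Define
$$
\|x\|=\max_n 2^{-n}|x_n|,\qquad w(x)=\sum_{n\ge1}4^{-n}|x_n|.
$$
Both functions are subadditive, $w$ is additive on disjoint sets, and
\begin{equation}\label{dom}
w(x)\le\sum_{n\ge1}2^{-n}\|x\|=\|x\|.
\end{equation}
The topology of $B$ is always the one given by the metric $\|x+y\|$.

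\begin{lemma}\label{B}
The space $B$ is complete, $B_0$ is dense in it, and all its distances are
rational.
\end{lemma}

\begin{proof}
The maximum defining $\|x\|$ is attained, so it is rational. The union of the
first $n$ rows of $x\in B$ is finite and tends to $x$. Let $(x^j)$ be a Cauchy
sequence. Sets at distance less than $2^{-n}$ have the same $n$-th row, so each
row stabilizes; let $x$ be the union of the limiting rows. If
$\|x^i+x^j\|\le\epsilon$ for $i,j\ge j_0$, then
$2^{-n}|(x+x^j)_n|\le\epsilon$ for all $n$ and all $j\ge j_0$. Hence $x\in B$
and $x^j\to x$.
\end{proof}

A metric space with rational distances is zero-dimensional, since its balls of
irrational radius are clopen.

A map defined on a subset of $I$ is {\it row-preserving} if it sends each point
to a point of the same row. Let $P$ be the group of row-preserving permutations
of $I$, and let $H$ be the group of all maps
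$$
h(x)=\sigma x+t,\qquad\sigma\in P,\ t\in B.
$$
These maps preserve both $\|x+y\|$ and $w(x+y)$.

\medskip
\noindent{\bf Example.} A set $x$ of $4^n$ points of the $n$-th row has
$w(x)=1$, and it can be reached from $\emptyset$ in $4^n$ steps of length
$2^{-n}$. Thus one can travel a long way in $B$ by arbitrarily small steps.
This is impossible in an ultrametric space.

\subsection{Admissible vectors and extension of contractions}

Following \cite{V}, a vector $(a_1,\dots,a_m)$ is {\it admissible} for a
distance matrix $(r_{ij})$ of order $m$ if
$$
|a_i-a_j|\le r_{ij}\le a_i+a_j\qquad(1\le i,j\le m).
$$
We use the following properties of the Urysohn space \cite{U}. It is a Polish
metric space, its isometry group acts transitively, and if $(a_i)$ is
admissible for the distance matrix of $u_1,\dots,u_m\in\U$, then there is
$u\in\U$ with $\delta(u,u_i)=a_i$ for all $i$.

A map $p$ from a subset of $B$ to $\U$ is called a {\it contraction} if
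$$
\delta(p(x),p(y))\le w(x+y)
$$
for all $x,y$ in its domain. Let $\cL$ be the set of contractions defined on
all of $B$. By (\ref{dom}) and Lemma \ref{B}, every contraction on $B_0$
extends uniquely to $B$. We may therefore identify $\cL$ with a closed subset
of $\U^{B_0}$, and with this topology $\cL$ is a Polish space.

\begin{lemma}\label{ext}
Every contraction defined on a nonempty finite subset of $B_0$ extends to an
element of $\cL$.
\end{lemma}

\begin{proof}
Since $B_0$ is countable, it suffices to add one point $z$ to the domain
$\{x^1,\dots,x^m\}$. Let $u_i$ be the image of $x^i$, and put
$$
a_i=\min_k\big(w(z+x^k)+\delta(u_k,u_i)\big).
$$
Clearly $|a_i-a_j|\le\delta(u_i,u_j)$. If the minima for $i$ and $j$ are
attained at $k$ and $l$, then
$$
a_i+a_j\ge\delta(u_i,u_k)+w(x^k+x^l)+\delta(u_l,u_j)\ge\delta(u_i,u_j).
$$
So the vector is admissible, and some $u\in\U$ satisfies
$\delta(u,u_i)=a_i\le w(z+x^i)$ for all $i$. Send $z$ to $u$.
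\end{proof}

In particular $\cL$ is nonempty.

\subsection{Amalgamation with a shift}

For a finite set $S\subset I$ let $2^S\subset B_0$ be the cube of its subsets.
We shall extend whole cubes rather than single points.

\begin{definition}
An {\it extension} is a tuple $(S,S',\tau,t,N,q)$, where $S\subset S'$ are
finite subsets of $I$, the map $\tau:S\to I$ is a row-preserving injection,
$t\in B_0$, $N\in\N$, and $q$ is a contraction on $2^{S'}$. It is
{\it admissible for} $p\in\cL$ if
\begin{equation}\label{adm}
\delta\big(q(x),p(\tau x+t)\big)<4^{-N}\qquad\mbox{for all }x\subset S.
\end{equation}
It is {\it $\epsilon$-realized in $p$} if there are a row-preserving injection
$\sigma:S'\to I$ extending $\tau$ and a point $e\in I_N$ such that
\begin{equation}\label{real}
\delta\big(q(x),p(\sigma x+t+\{e\})\big)<\epsilon\qquad\mbox{for all }x\subset S'.
\end{equation}
\end{definition}

Thus an error of size $4^{-N}$ is to be removed by shifting the cube through
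one point of the $N$-th row. The next lemma shows that there is always room to
do this.

\begin{lemma}\label{amalg}
Let an extension be admissible for $p_0\in\cL$, and let $K\subset I$ be finite.
Then there is $p\in\cL$ which agrees with $p_0$ on $2^K$ and in which the
extension is $\epsilon$-realized for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Enlarge $K$ so that it contains $\tau(S)$ and $t$. The rows are infinite, so
$\tau$ extends to a row-preserving injection $\sigma:S'\to I$ with
$\sigma(S'\setminus S)\cap K=\emptyset$. Choose $e\in I_N$ outside
$K\cup\sigma(S')$, and define
$$
p(y)=p_0(y)\quad(y\subset K),\qquad
p(\sigma x+t+\{e\})=q(x)\quad(x\subset S').
$$
The two cubes are disjoint, since the elements of the second contain $e$. On
each of them $p$ is a contraction.

Take $y\subset K$ and $x\subset S'$, and put $x'=x\cap S$, $x''=x\setminus S$.
The sets $y+\tau x'+t$, $\sigma x''$ and $\{e\}$ are pairwise disjoint.
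Therefore, by (\ref{adm}),
\begin{align*}
\delta(p_0(y),q(x))
&\le\delta\big(p_0(y),p_0(\tau x'+t)\big)+\delta\big(p_0(\tau x'+t),q(x')\big)
  +\delta(q(x'),q(x))\\
&\le w(y+\tau x'+t)+4^{-N}+w(x'')\\
&=w(y+\sigma x+t+\{e\}).
\end{align*}
So $p$ is a contraction on the union of the two cubes. Extend it by Lemma
\ref{ext}.
\end{proof}

\section{Universal contractions and the Urysohn space}

\subsection{Universal contractions}

The following definition is modelled on that of a universal matrix in \cite{V}.

\begin{definition}
A contraction $p\in\cL$ is {\it universal} if every extension admissible for
$p$ is $\epsilon$-realized in $p$ for every $\epsilon>0$.
\end{definition}

\begin{theorem}\label{generic}
The universal contractions form a dense $G_\delta$ subset of $\cL$.
\end{theorem}

\begin{proof}
For each finite $S'\subset I$, the contractions on $2^{S'}$ form a separable
space in the uniform metric. Fix a countable dense subset of it. There are only
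countably many extensions $\xi$ whose last entry $q$ is taken from these
subsets. For such a $\xi$ and a rational $\epsilon>0$, let $O(\xi,\epsilon)$ be
the set of $p\in\cL$ such that either $\xi$ is not admissible for $p$, or $\xi$
is $\epsilon$-realized in $p$.

The first condition is closed and the second is open, so $O(\xi,\epsilon)$ is a
$G_\delta$ set. Every neighbourhood of a point $p_0$ contains, for some finite
$K$, all the contractions which agree with $p_0$ on $2^K$. By Lemma
\ref{amalg}, $O(\xi,\epsilon)$ is dense. The intersection of all these sets is
a dense $G_\delta$ by Baire's theorem, and it contains every universal
contraction.

Conversely, let $p$ lie in the intersection, and consider any extension
admissible for $p$ and any rational $\epsilon>0$. The inequalities (\ref{adm})
are strict and finite in number. So we can replace $q$ by a contraction from
the countable set, at distance less than $\epsilon$ from $q$, and keep
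admissibility. The new extension is $\epsilon$-realized in $p$, and the
original one is then $2\epsilon$-realized.
\end{proof}

\begin{lemma}\label{dense}
If $p$ is universal, then $p(B_0)$ is dense in $\U$.
\end{lemma}

\begin{proof}
Let $M$ be the closure of $p(B_0)$, and suppose $\delta(u,M)\le1/8$. Then
$\delta(u,p(t))<1/4$ for some $t\in B_0$. The extension with $S=S'=\emptyset$,
$N=1$, $q(\emptyset)=u$ and this $t$ is admissible, so $u\in M$.

For two points at distance $D>1/8$ the vector $(1/8,D-1/8)$ is admissible.
Hence any two points of $\U$ are joined by a finite chain with steps at most
$1/8$. It follows that $M=\U$.
\end{proof}

\subsection{Uniqueness and lifting of isometries}

\begin{theorem}\label{unique}
If $p$ and $p'$ are universal contractions, then $p=p'\circ h$ for some
$h\in H$.
\end{theorem}

\begin{proof}
Enumerate $I=\{i_1,i_2,\dots\}$. We construct finite sets $S_m\subset I$,
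row-preserving injections $\sigma_m:S_m\to I$, each extending the previous one,
and elements $s^m,t^m\in B_0$ such that
\begin{equation}\label{state}
\delta\big(p(x+s^m),\,p'(\sigma_mx+t^m)\big)<4^{-m}\qquad\mbox{for all }x\subset S_m.
\end{equation}
For $m=1$ take $S_1=s^1=\emptyset$ and choose $t^1$ by Lemma \ref{dense}.

Let $m=2j-1$. Put $S_{m+1}=S_m\cup\{i_j\}$ and $q(x)=p(x+s^m)$ for
$x\subset S_{m+1}$. By (\ref{state}) the extension
$(S_m,S_{m+1},\sigma_m,t^m,m,q)$ is admissible for $p'$, so it is
$4^{-m-1}$-realized in $p'$. This gives an injection $\sigma_{m+1}$ extending
$\sigma_m$ and a point $e_m\in I_m$ such that (\ref{state}) holds at step $m+1$
with $s^{m+1}=s^m$ and $t^{m+1}=t^m+\{e_m\}$.

Let $m=2j$. Put $T=\sigma_m(S_m)$, $T'=T\cup\{i_j\}$ and $q(y)=p'(y+t^m)$ for
$y\subset T'$. The extension $(T,T',\sigma_m^{-1},s^m,m,q)$ is admissible for
$p$. Let $\sigma':T'\to I$ and $e_m\in I_m$ give a $4^{-m-1}$-realization of it
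in $p$. Then (\ref{state}) holds at step $m+1$ with
$$
S_{m+1}=\sigma'(T'),\quad\sigma_{m+1}=(\sigma')^{-1},\quad
s^{m+1}=s^m+\{e_m\},\quad t^{m+1}=t^m.
$$

The union $\sigma$ of the maps $\sigma_m$ has domain and range $I$, so
$\sigma\in P$. The points $e_m$ lie in different rows. Hence for $l>m$ both
$\|s^l+s^m\|$ and $\|t^l+t^m\|$ are at most $2^{-m}$, and the two sequences
converge to some $s,t\in B$. Passing to the limit in (\ref{state}), we get
$p(x+s)=p'(\sigma x+t)$ for all $x\in B_0$, and by continuity for all $x\in B$.
The map $h(x)=\sigma(x+s)+t$ is as required.
\end{proof}

\begin{corollary}\label{lift}
Let $p$ be universal. For every $g\in\Iso(\U)$ there is $h\in H$ with
$g\circ p=p\circ h$. Moreover $p(B)=\U$.
\end{corollary}

\begin{proof}
An extension with last entry $q$ is admissible for $g\circ p$, or
$\epsilon$-realized in it, exactly when the same is true for $p$ and the
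extension with last entry $g^{-1}\circ q$. So $g\circ p$ is universal, and
Theorem \ref{unique} applies. In particular $p(B)$ is invariant under the
transitive group $\Iso(\U)$.
\end{proof}

Back-and-forth arguments with decreasing errors go back to Urysohn \cite{U};
see \cite{KS} for the Gurari\u\i\ space and \cite{D} for generic Lipschitz maps
defined on $\U$. Here the domain has only rational distances, and in each row
the construction is exact. All the errors are absorbed by a translation, which
at step $m$ changes only in the $m$-th row.

\section{Spaces with rational distances as complete invariants}

Fix a universal contraction $p$, and an enumeration $q_1,q_2,\dots$ of the
positive rationals. To each nonempty closed set $F\subset\U$ we now attach a
space with rational distances which determines $F$ up to an isometry of $\U$.

Put $d(x,y)=\min(1,\|x+y\|)$ for $x,y\in B$. Let ${\rm Fin}$ be the group of
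finite subsets of $\N$. On the group $\Gamma=B\times B\times{\rm Fin}$ consider
the invariant metric
$$
\Delta\big((x,y,a),(x',y',a')\big)=2d(x,x')+d(y,y')+4|a+a'|.
$$
By Lemma \ref{B}, $\Gamma$ is a Polish metric space with rational distances.
The group $H$ acts on it by the isometries $\hat h(x,y,a)=(hx,hy,a)$.

Define closed sets $L^k_F\subset B\times B$, $k\ge0$, by
\begin{align*}
L^0_F&=\{(x,x):x\in B\},\\
L^{2j-1}_F&=\overline{\{(x,y):\delta(p(x),p(y))<q_j\}},\\
L^{2j}_F&=\overline{\{(x,x):\delta(p(x),F)<q_j\}}.
\end{align*}
They are nonempty, because $p$ is onto. They also determine the two functions
used to define them:
\begin{equation}\label{recover}
\begin{aligned}
\delta(p(x),p(y))&=\inf\{q_j:(x,y)\in L^{2j-1}_F\},\\
\delta(p(x),F)&=\inf\{q_j:(x,x)\in L^{2j}_F\}.
\end{aligned}
\end{equation}
Indeed, membership follows from the strict inequality, and by continuity it
implies the non-strict one. Let $[k]=\{1,\dots,k\}$, $[0]=\emptyset$, and put
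$$
C_F=\bigcup_{k\ge0}L^k_F\times\{[k]\}\subset\Gamma.
$$
We call the $k$-th term the $k$-th {\it layer}. Different layers are at
distance at least $4$ from each other, so $C_F$ is closed. Thus $(C_F,\Delta)$
is a Polish metric space with rational distances.

\begin{lemma}\label{code}
For nonempty closed sets $F,F'\subset\U$ the following are equivalent:

1) $gF=F'$ for some $g\in\Iso(\U)$;

2) $\hat h(C_F)=C_{F'}$ for some $h\in H$;

3) the spaces $C_F$ and $C_{F'}$ are isometric.
\end{lemma}

\begin{proof}
Suppose 1) holds, and take $h$ from Corollary \ref{lift}. Then
$\delta(p(hx),p(hy))=\delta(p(x),p(y))$ and $\delta(p(hx),F')=\delta(p(x),F)$.
This gives 2), and 2) clearly implies 3).

Let $\varphi:C_F\to C_{F'}$ be an isometry onto. For points of the layers $k$
and $l$, the integer part of $\Delta/4$ equals $|k-l|$. So $\varphi$ induces a
bijection of $\{0,1,2,\dots\}$ which preserves $|k-l|$. Such a bijection is the
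identity, and hence $\varphi$ preserves the number of each layer. On layer $0$
we have $\Delta=3d$. Therefore
$\varphi(u,u,\emptyset)=(fu,fu,\emptyset)$ for an isometry $f$ of $(B,d)$ onto
itself.

Now let $\varphi(x,y,[k])=(x',y',[k])$. Comparing the distances to the points
of layer $0$, we obtain
\begin{equation}\label{two}
2d(x,u)+d(y,u)=2d(x',fu)+d(y',fu)\qquad\mbox{for all }u\in B.
\end{equation}
The left side is at least $d(x,u)+d(x,y)$, and equals $d(x,y)$ at $u=x$. So it
has a unique minimum, at $u=x$. In the same way the right side has a unique
minimum, at $fu=x'$. Hence $x'=fx$. Then (\ref{two}) gives
$d(y,u)=d(y',fu)$ for all $u$, so that $y'=fy$.

Thus $f\times f$ maps $L^k_F$ onto $L^k_{F'}$ for every $k$. By
(\ref{recover}),
$$
\delta(p(fx),p(fy))=\delta(p(x),p(y)),\qquad\delta(p(fx),F')=\delta(p(x),F).
$$
Since $p$ and $f$ are onto, the first identity shows that $g(p(x))=p(fx)$
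defines an isometry $g$ of $\U$ onto itself. The second says that
$\delta(gu,F')=\delta(u,F)$ for all $u\in\U$. As $F$ and $F'$ are closed,
$gF=F'$.
\end{proof}

\begin{theorem}\label{main}
Isometry is complete on the class of Polish metric spaces with rational
distances. In particular, it is complete on the class of zero-dimensional
Polish metric spaces.
\end{theorem}

\begin{proof}
Let $F_r$ be as in Theorem \ref{known}. By Lemma \ref{code}, $r\cong r'$ if and
only if $C_{F_r}$ and $C_{F_{r'}}$ are isometric. It remains to choose a
distance matrix for $C_{F_r}$ in a Borel way.

Fix an enumeration of the countable dense subgroup
$\Gamma_0=B_0\times B_0\times{\rm Fin}$ of $\Gamma$. Let $D_r\subset\Gamma_0$
consist of the following points, where $x,y\in B_0$ and $j\in\N$:
\begin{itemize}
\item all points $(x,x,\emptyset)$;
\item the points $(x,y,[2j-1])$ with $\delta(p(x),p(y))<q_j$;
\item the points $(x,x,[2j])$ with $\delta(p(x),F_r)<q_j$.
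\end{itemize}
The inequalities are open conditions and $B_0$ is dense in $B$, so $D_r$ is an
infinite dense subset of $C_{F_r}$. For each $\gamma\in\Gamma_0$ the set
$\{r:\gamma\in D_r\}$ is Borel. Hence the $i$-th element $\gamma_i(r)$ of $D_r$
is a Borel function of $r$, and
$\Phi(r)=\big(\Delta(\gamma_i(r),\gamma_j(r))\big)_{i,j\in\N}$ is the required
map.
\end{proof}

Note that the theorem concerns all the distances of the complete space. Every
uncountable connected space has irrational distances, even when it is the
completion of a rational matrix, as $\U$ is.

\section{Distance sets, homogeneous spaces and Polish groups}

The rationals can be replaced by any set which is dense near zero. We shall use
the following standard fact. If $\theta:[0,\infty)\to[0,\infty)$ is continuous,
concave and strictly increasing, with $\theta(0)=0$, then $\theta$ is
subadditive. Composition with $\theta$ therefore takes a metric to a uniformly
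equivalent one, and it does not change the set of isometries between two
spaces.

\begin{theorem}\label{sets}
Let $A\subset(0,\infty)$. Isometry is complete on the class of Polish metric
spaces with nonzero distances in $A$ if and only if $A$ is dense in some
interval $(0,c)$.
\end{theorem}

\begin{proof}
Let $A$ be dense in $(0,c)$. By Theorem \ref{main} it is enough to find a
function $\theta$ as above with $\theta(q_i)\in A$ for all $i$. Start with
$\theta_0(t)=\frac c2\cdot\frac t{1+t}$. Let $\psi_i$ be a smooth function with
compact support in $(0,\infty)$, equal to $1$ at $q_i$ and to $0$ at
$q_1,\dots,q_{i-1}$. Choose real numbers $\epsilon_i$ successively so that
$$
|\epsilon_i\psi_i^{(k)}|\le2^{-i-1}|\theta_0^{(k)}|\quad\mbox{on }(0,\infty)
\quad(k=0,1,2)
$$
and $\theta_i=\theta_{i-1}+\epsilon_i\psi_i$ satisfies $\theta_i(q_i)\in A$.
This is possible: the first condition holds for all small $\epsilon_i$, and
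$\theta_{i-1}(q_i)\in(0,c)$ because
$\theta_0/2\le\theta_{i-1}\le3\theta_0/2$. The limit $\theta$ obeys the same
bounds, and on $(0,\infty)$ it satisfies $\theta'\ge\theta_0'/2>0$ and
$\theta''\le\theta_0''/2<0$. Finally $\theta(q_i)=\theta_i(q_i)\in A$.

The converse is known \cite{CMM}; we recall the argument. Suppose that $A$
misses intervals $(s_j,t_j)$ with $0<s_j<t_j\to0$, and let $X$ have its nonzero
distances in $A$. Call two points $j$-equivalent if they are joined by a chain
with steps less than $t_j-s_j$. Such a chain cannot jump over the gap, so the
$j$-classes are open sets of diameter at most $s_j$. Form the countable
structure whose elements are the pairs $(j,K)$, where $K$ is a $j$-class. Give
it a predicate for each $j$, and for each rational $q$ the relation ``all
distances between $K$ and $K'$ are at most $q$''. This structure is computed in
a Borel way from a distance matrix of $X$.

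Isometric spaces give isomorphic structures. Conversely, an isomorphism takes
the classes containing a point $x$ to a sequence of sets converging to a point
$f(x)$. The map $f$ preserves distances and has dense image, so it is an
isometry onto. Thus these spaces are classified by countable structures. Some
orbit equivalence relations are not \cite{H}, so by Theorem \ref{known}
isometry is not complete on this class.
\end{proof}

Next we show that homogeneity does not simplify the problem. Recall that a
metric space is {\it homogeneous} if its isometry group acts transitively.

\begin{theorem}\label{homog}
Isometry is complete on the class of homogeneous zero-dimensional Polish metric
spaces. In fact it is complete on the class of complete invariant metrics
compatible with the topology of the single zero-dimensional group
$\Gamma\times{\bf Z}_2$.
\end{theorem}

\begin{proof}
Let $\theta(t)=t/(1+t)$. For a nonempty closed set $F\subset\U$ put
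$$
\nu_F(\gamma,0)=\theta(\Delta(\gamma,0)),\qquad
\nu_F(\gamma,1)=1+\theta(\Delta(\gamma,C_F)).
$$
This function is subadditive. For two summands with second coordinate $0$ this
follows from the subadditivity of $\theta$. For one summand of each kind use
also $\Delta(\gamma+\gamma',C_F)\le\Delta(\gamma,C_F)+\Delta(\gamma',0)$. For
two summands with second coordinate $1$, the value at the sum is less than $1$.
So $\nu_F$ defines an invariant metric on $\Gamma\times{\bf Z}_2$. It is
complete and gives the product topology. Denote the resulting space by $Y_F$.

The sphere of radius $1$ about the origin of $Y_F$ is $C_F\times\{1\}$, with
the metric $\theta\circ\Delta$. If $Y_F$ and $Y_{F'}$ are isometric, then after
a translation the isometry fixes the origin. Hence $C_F$ and $C_{F'}$ are
isometric.

Conversely, let $C_F$ and $C_{F'}$ be isometric. By Lemma \ref{code},
$C_{F'}=\hat h(C_F)$ for some $h\in H$. Write
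$\hat h(\gamma)=\lambda\gamma+\gamma_0$, where $\lambda$ is an isometric
automorphism of the group $\Gamma$. Since $\Gamma$ has exponent $2$, the map
$$
(\gamma,i)\mapsto(\lambda\gamma+i\gamma_0,\,i)
$$
is an automorphism of $\Gamma\times{\bf Z}_2$. It carries $\nu_F$ to
$\nu_{F'}$, so $Y_F$ and $Y_{F'}$ are isometric.

Therefore $r\cong r'$ if and only if $Y_{F_r}$ and $Y_{F_{r'}}$ are isometric.
The distance matrix of the dense set $\Gamma_0\times{\bf Z}_2$ is a Borel
function of $r$, because
$\Delta(\gamma,C_{F_r})=\inf_i\Delta(\gamma,\gamma_i(r))$ in the notation of
the proof of Theorem \ref{main}.
\end{proof}

\begin{remark}
The isometries constructed in this proof are group isomorphisms. So the same
reduction works for isometric isomorphism of zero-dimensional Polish groups of
exponent $2$ with invariant metrics.
\end{remark}

Finally we turn to the groups themselves. Give $P$ the topology of pointwise
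convergence on $I$. It acts on $B$ by isometric automorphisms, and for finite
$x$ the map $\sigma\mapsto\sigma x$ is locally constant. So the action is
continuous. Hence $H=B\rtimes P$, with the product topology, is a
zero-dimensional Polish group acting continuously on $B$.

\begin{theorem}\label{groups}
Every Polish group is a topological quotient of a closed subgroup of $H$, and
thus of a zero-dimensional Polish group.
\end{theorem}

\begin{proof}
The elements $h\in H$ such that $\delta(p(hx),p(hy))=\delta(p(x),p(y))$ for all
$x,y$ form a closed subgroup $H_p$. Since $p$ is onto, each of them defines an
isometry $\pi(h)$ of $\U$ by $\pi(h)(p(x))=p(hx)$. This formula shows that
$\pi:H_p\to\Iso(\U)$ is a homomorphism, continuous for the topology of
pointwise convergence. It is onto by Corollary \ref{lift}.

By Uspenskij's theorem \cite{Us}, every Polish group $G$ is isomorphic to a
closed subgroup of $\Iso(\U)$. The restriction $\pi:\pi^{-1}(G)\to G$ is a
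continuous surjective homomorphism of Polish groups, and so it is open.
\end{proof}

Arhangel'skii \cite{A} proved that every topological group is a quotient of a
zero-dimensional topological group. The point of Theorem \ref{groups} is that
for a Polish group the cover can be chosen Polish, and inside one explicit
group.

Two questions remain. The spaces of Theorem \ref{main} have rational distances
but are not homogeneous, while those of Theorem \ref{homog} are homogeneous but
may have irrational distances. Is isometry complete on the class of spaces with
both properties? Our construction also says nothing about ultrahomogeneous
spaces, in which every isometry between finite subsets extends to the whole
space. What is the complexity of the isometry problem for the zero-dimensional
ones?

\end{document}
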